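# Cutoff for the $ax+b$ Markov chain modulo prime powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the mixing time of the Markov chain $x_{n+1}=ax_n+b_n$ modulo powers of a fixed prime, for almost every multiplier $a$. The same is done for all moduli composed of a fixed finite set of primes. The chain has a cutoff at the entropic time. The profile is Gaussian unless the increments are uniform on their support, in which case the window is at most a power of $\log\log q$. The results are unconditional.

## 0. Introduction

**0.1.** Let $\mu$ be a finitely supported probability measure on $\mathbb Z$, let $b_0,b_1,\dots$ be independent with law $\mu$, and let $a$ be a unit modulo $q$. The Markov chain
$$x_{n+1}=ax_n+b_n \pmod q \tag{0.1}$$
is a randomly perturbed linear congruential generator. Chung, Diaconis and Graham [CDG] showed that for $a=2$ and $\mu$ uniform on $\{-1,0,1\}$ it mixes in $O(\log q\log\log q)$ steps for every odd $q$, and in $O(\log q)$ steps for almost every odd $q$. Eberhard and Varjú [EV] found the asymptotics of the mixing time for a fixed integer $a$ and almost every $q$, under a lower bound on the entropy rate.

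For a typical multiplier one expects the chain to mix as soon as its increments have supplied enough entropy. This happens at time $H^{-1}\log q$, where $H$ is the entropy of $\mu$. The expectation has been studied for prime $q$. Estimates of Konyagin [Ko] give the bound $(\log q)^{2+o(1)}$ when $a$ has large order, see [BV, §2]. Breuillard and Varjú [BV] obtained $O(\log q\log\log q)$ for every prime $q$ and most $a$. Assuming the Riemann hypothesis for Dedekind zeta functions, they proved a cutoff at time $H^{-1}\log q$, with window $O(\sqrt{\log q})$, for most primes $q$ and most $a$.

Here we settle the problem for powers of a fixed prime. These include $q=2^k$, the modulus of machine arithmetic [Kn, Ch. 3]. As far as we know, not even the bound $O(\log q)$ for a typical multiplier was available in this case. The arguments of [BV] do not apply, for two reasons. There is no family of primes to average over. Moreover, the degree of a polynomial does not bound the number of its roots modulo $p^k$: a single double root produces about $p^{k/2}$ of them.

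**0.2.** Fix a finite nonempty set $S$ of primes. Let $\mathcal N_S$ be the set of positive integers with all prime factors in $S$, and let $\mathcal O=\prod_{p\in S}\mathbb Z_p$. An element $a\in\mathcal O^\times$ defines a unit modulo every $q\in\mathcal N_S$. Haar probability measure on $\mathcal O$ or on $\mathbb Z_p$ is denoted by $\lambda$. We assume throughout that
$$\text{for no } p\in S \text{ is }\mu\text{ supported in one residue class modulo }p. \tag{0.2}$$
Otherwise $x_n \bmod p$ would be deterministic.

Let $\delta_{q,a}(n)\in[0,1]$ be the total variation distance between the law of $x_n$ and the uniform distribution on $\mathbb Z/q\mathbb Z$. It is non-increasing in $n$ and does not depend on the starting point. Put
$$\tau_{q,a}(\varepsilon)=\min\{n\mid \delta_{q,a}(n)\le\varepsilon\},\qquad I_n=-\sum_{i<n}\log\mu(b_i).$$
Let $H$ and $\sigma^2$ be the mean and the variance of $I_1$, and let $\Phi$ be the standard normal distribution function.

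**Theorem.** *For $\lambda$-almost every $a\in\mathcal O^\times$ and every $\varepsilon\in(0,1)$, as $q\to\infty$ in $\mathcal N_S$,*
$$\tau_{q,a}(\varepsilon)=\frac{\log q}{H}+\frac{\sigma\,\Phi^{-1}(1-\varepsilon)}{H^{3/2}}\sqrt{\log q}+o\big(\sqrt{\log q}\big).$$
*If $\mu$ is uniform on its support, then*
$$\tau_{q,a}(\varepsilon)=\frac{\log q}{H}+O\big((\log\log q)^{64}\big).$$

In particular, these asymptotics hold for a proportion $1-o(1)$ of the units modulo $q$. Some multipliers must be excluded. For $a=1$ the chain is diffusive. For an integer $a\ge2$ with $\log a<H$, the variable $x_n$ takes only $O(a^n)$ values, so mixing is slower.

**0.3.** Theorem 0.2 follows from a bound valid at all times.

**Theorem.** *Put $T=(\log\log q)^{64}$. For $\lambda$-almost every $a\in\mathcal O^\times$, as $q\to\infty$ in $\mathcal N_S$ and uniformly in $n\ge0$,*
$$\mathbb P(I_n\le\log q-T)-o(1)\ \le\ \delta_{q,a}(n)\ \le\ \mathbb P(I_n<\log q+T)+o(1).$$

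The lower bound is a counting argument which applies to any function of $b_0,\dots,b_{n-1}$. So no map from words to residues can do substantially better than evaluation at a typical $a$. For example, for almost every odd $a\in\mathbb Z_2$, all but $o(2^k)$ residues modulo $2^k$ are sums of distinct powers $a^i$ with $0\le i\le k+O((\log k)^{64})$.

**0.4.** Started at $0$, the chain has at time $n$ the law of $F(a)$, where $F=\sum_{i<n}b_iX^i$. Thus we are projecting a measure on the space of polynomials along the moment curve $(1,a,a^2,\dots)$.

Such restricted projections have been studied in a fixed dimension. See Gan, Guo and Wang [GGW], Zahl [Z] and Jeon and Oh [JO] over $\mathbb R$, and Johnsrude and Lin [JL] over $\mathbb Q_p$ with $p$ larger than the dimension. In our problem $p$ is fixed and the dimension grows. In addition, a loss of $q^{\epsilon}$ in the counting estimates would hide the cutoff window.

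We therefore prove a counting estimate with an explicit, much smaller loss (Theorem 3.1). Its proof combines a stopping time argument with the fact that $p$-adic polynomials are $(C,\alpha)$-good in the sense of [KM]. The preliminary localization of the frequency in §3.1 is modelled on that of Pramanik and Seeger [PS]. The only substantial results used without proof are three classical facts about integer polynomials, stated in §4.1.

**0.5.** In §1 we discuss good functions and deduce a bound for oscillatory integrals. §2 contains the stopping time argument, and the two are combined in §3 to prove the counting estimate. In §4 we show that an integer polynomial of large degree and bounded height is determined by a few of its Taylor coefficients at a typical point. In §5 we prove that a single digit of $F(a)$ is equidistributed. Theorems 0.2 and 0.3 are proved in §6, and §7 contains a further application and some open questions.

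## 1. Good functions and oscillatory integrals

**1.1.** Throughout §§1–4 the prime $p$ is fixed, and implied constants may depend on it. Let $v$ be the valuation on $\overline{\mathbb Q}_p$ with $v(p)=1$. A *ball of level $u$* is a set $B_u(a)=a+p^u\mathbb Z_p$, where $a\in\mathbb Z_p$ and $u\ge0$ is an integer.

For $G\in\overline{\mathbb Q}_p[X]$ let $v(G)$ be the least valuation of a coefficient. By Gauss's lemma, $v(G_1G_2)=v(G_1)+v(G_2)$. Congruences between polynomials are understood coefficientwise. We write
$$G_{a,u}(X)=G(a+p^uX).$$
Factoring a nonzero $G$ into linear factors gives
$$v(G_{a,u})=v(G)+\sum_\alpha\min\big(u,v(a-\alpha)\big),\qquad v\big(G(a)\big)=v(G)+\sum_\alpha v(a-\alpha). \tag{1.1}$$
Both sums run over the roots $\alpha$ of $G$ with $v(\alpha)\ge0$, counted with multiplicity.

**1.2.** Polynomials over $\mathbb Q_p$ are $(C,\alpha)$-good, see [To, Lemma 4.1] and [KT, Lemma 2.4]. We need the following explicit version.

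**Lemma.** *Let $d\ge1$, let $G\in\mathbb Q_p[X]$ be nonzero of degree at most $d$, and let $t>0$. Then*
$$\lambda\big\{a\in\mathbb Z_p\bigm| v(G(a))\ge v(G)+t\big\}\le d\,p^{-t/d}.$$

*Proof.* By (1.1), every such $a$ satisfies $v(a-\alpha)\ge t/d$ for some root $\alpha$. Two points with this property for the same $\alpha$ are at distance at most $p^{-t/d}$. So each root accounts for a set of measure at most $p^{-t/d}$. ∎

**1.3.** Let $\psi$ be the standard additive character of $\mathbb Q_p$, with kernel $\mathbb Z_p$. The next lemma is a weak form of Hua's bound for complete exponential sums.

**Lemma.** *Let $d\ge1$ and let $G\in\mathbb Q_p[X]$ have degree at most $d$. If $\big|\int_{\mathbb Z_p}\psi(G(x))\,d\lambda(x)\big|\ge\frac12$, then $v\big(G-G(0)\big)\ge-4d^2$.*

*Proof.* Write $v(G-G(0))=-\ell$. We may assume that $\ell\ge2$. Put $s=\lceil\ell/2\rceil$. For $x,y\in\mathbb Z_p$ we have
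$$G(x+p^sy)\equiv G(x)+p^syG'(x)\pmod{\mathbb Z_p}.$$
So the integral over $B_s(x)$ vanishes unless $v(G'(x))\ge-s$. Therefore the set of $x$ with $v(G'(x))\ge -s$ has measure at least $\frac12$.

On the other hand, $v(G')\le-\ell+\log_2d$. Put $t=\lfloor\ell/2\rfloor-\log_2d$. If $t>0$, Lemma 1.2 gives $\frac12\le dp^{-t/d}$. Hence in all cases $t\le d\log_2(2d)\le d^2$. Since $\log_2 d\le d^2-1$, it follows that $\ell\le4d^2$. ∎

## 2. Balls on which a function is flat

**2.1.** Let $g:\mathbb Z_p\to\mathbb C$ be bounded and measurable, and let $g_B$ denote its average over a ball $B$. Fix an integer $m\ge1$. Say that $g$ is *flat* on a ball $B$ of level $u$ if $g_B\ne0$ and
$$p^{-m}\sum_{B'}|g_{B'}-g_B|^2\le\tfrac1{16}|g_B|^2,$$
where $B'$ runs over the $p^m$ balls of level $u+m$ contained in $B$.

A function whose average is not too small is flat at nearly all levels, on a set which is not too small.

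**Proposition.** *Let $|g|\le1$, and let $L,j\ge1$ be integers. Let $B$ be a ball of level $u_0$ with $|g_B|>1.01^{-L}$. Then there is a set $E\subset B$ with*
$$\lambda(E)\ge(2p^m)^{-L}\lambda(B)$$
*and the following property. For every $a\in E$, the integers $u\in[u_0,j)$ for which $g$ is not flat on $B_u(a)$ can be covered by at most $L-1$ intervals of $m$ consecutive integers.*

*Proof.* We use induction on $L$. The case $L=1$ is included in the argument. Put $M=|g_B|$. Call a ball $D\subset B$ *stopping* if at least one of the following holds:

1. the level of $D$ is at least $j$;
2. $|g_D|<0.99M$;
3. $D$ contains a ball $D^*$, whose level exceeds that of $D$ by $m$, with $|g_{D^*}|\ge1.01M$.

The maximal stopping balls form a finite partition of $B$. If $D$ is not stopping, then $g$ is flat on $D$, because
$$p^{-m}\sum_{D'}|g_{D'}-g_D|^2=p^{-m}\sum_{D'}|g_{D'}|^2-|g_D|^2\le(1.01^2-0.99^2)M^2\le\tfrac1{16}|g_D|^2 .$$

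Every maximal stopping ball $D$ satisfies $|g_D|\le1.01M$. This is clear if $D=B$. Otherwise the parent of $D$ fails (3), so $g_D$ is an average of numbers of modulus less than $1.01M$.

Let $\theta$ be the proportion of $B$ covered by the maximal stopping balls satisfying (2). Then
$$M\le0.99M\theta+1.01M(1-\theta),$$
so $\theta\le\frac12$.

Now let $D$ be a maximal stopping ball which fails (2). If it satisfies (1), include all of $D$ in $E$. Otherwise choose $D^*$ as in (3). Then
$$1\ge|g_{D^*}|>1.01^{-(L-1)},$$
which forces $L\ge2$. Include in $E$ the subset of $D^*$ given by the induction hypothesis. Its measure is at least $p^{-m}(2p^m)^{-(L-1)}\lambda(D)$. For its points, the $m$ levels from that of $D$ up to, but excluding, that of $D^*$ make up one additional interval.

Summing over $D$ gives the required bound for $\lambda(E)$. ∎

## 3. Polynomials correlating with an oscillating function

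**3.1.** Call a measurable function $f:\mathbb Z_p\times\mathbb Z_p\to\mathbb C$ *$j$-oscillating* if $|f|\le1$, the value $f(a,x)$ depends on $x$ only modulo $p^j$, and
$$\sum_{y=0}^{p-1}f(a,x+p^{j-1}y)=0\quad\text{for all }a,x.$$

**Theorem.** *There is $C=C(p)$ with the following property. Let $d,j\ge1$ be integers, let $t\ge1$, and let $f$ be $j$-oscillating. Then the polynomials $F\in\mathbb Z_p[X]$ of degree at most $d$ satisfying*
$$\Big|\int_{\mathbb Z_p}f\big(a,F(a)\big)\,d\lambda(a)\Big|\ge e^{-t} \tag{3.1}$$
*lie in at most $p^j\exp\big(C(d^4+\log j)(d^2+t)\big)$ classes modulo $p^j$.*

The factor $p^j$ is necessary, as the function $f(a,x)=\psi(x/p^j)$ and the constant polynomials show.

For the proof put
$$m=4d^2+d,\qquad \ell=j-4d^2 .$$
Flatness will refer to this $m$. If $j\le m$, there are at most $p^{m(d+1)}$ classes altogether, and the theorem holds. So assume $j>m$.

For $\xi\in\{0,\dots,p^m-1\}$ define
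$$f_\xi(a,x)=p^{-m}\sum_{y=0}^{p^m-1}f(a,x+p^{j-m}y)\,\psi(-\xi y/p^m).$$
Then $f=\sum_\xi f_\xi$, $|f_\xi|\le1$, and
$$f_\xi(a,x+p^{j-m}y)=\psi(\xi y/p^m)f_\xi(a,x)\qquad(y\in\mathbb Z_p). \tag{3.2}$$
Since $f$ is $j$-oscillating, $f_\xi=0$ whenever $p\mid\xi$. Hence every $F$ satisfying (3.1) also satisfies
$$\Big|\int_{\mathbb Z_p} f_\xi\big(a,F(a)\big)\,d\lambda(a)\Big|\ge e^{-t}p^{-m} \tag{3.3}$$
for some $\xi$ prime to $p$. Fix such a $\xi$, and write $g^F(a)=f_\xi(a,F(a))$.

**3.2.** At a flat level, a congruence between two polynomials passes from a ball to its parent with no loss of precision.

**Lemma.** *Let $F,\tilde F\in\mathbb Z_p[X]$ have degree at most $d$. Suppose that $g^F$ and $g^{\tilde F}$ are both flat on $B=B_u(a)$, and that $F_{a,u+1}\equiv\tilde F_{a,u+1}\pmod{p^\ell}$. Then $F_{a,u}\equiv\tilde F_{a,u}\pmod{p^\ell}$.*

*Proof.* Passing from level $u$ to level $u+1$ multiplies the coefficient of $X^i$ by $p^i$. Since $\ell-d=j-m$, the hypothesis gives
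$$\tilde F_{a,u}-F_{a,u}=p^{j-m}G,\qquad G\in\mathbb Z_p[X],\quad v\big(G(0)\big)\ge d .$$
We must show that $v(G)\ge d$.

Put $\chi(x)=\psi(\xi G(x)/p^m)$. By (3.2),
$$g^{\tilde F}(a+p^ux)=\chi(x)\,g^F(a+p^ux)\qquad(x\in\mathbb Z_p).$$
The function $\chi$ depends only on $x\bmod p^m$. Hence for $B'=B_{u+m}(a+p^ux)$ we have
$$g^{\tilde F}_{B'}=\chi(x)\,g^F_{B'}.$$

By symmetry we may assume $|g^{\tilde F}_B|\le|g^F_B|$. Flatness and the triangle inequality in $L^2(\mathbb Z_p)$ give
$$\big\|\chi\, g^F_B-g^{\tilde F}_B\big\|_2\le\tfrac14|g^F_B|+\tfrac14|g^{\tilde F}_B|\le\tfrac12|g^F_B| .$$
As $g_B^F\neq0$, the function $\chi$ is within $\frac12$ of a constant in $L^2$. Its variance $1-|\int\chi\,d\lambda|^2$ is therefore at most $\frac14$.

So Lemma 1.3 applies to $\xi G/p^m$. Since $\xi$ is a unit, it yields $v(G-G(0))\ge m-4d^2=d$. ∎

**3.3.** *Proof of Theorem 3.1.* Let $\mathcal F$ be a set of polynomials of degree at most $d$ which satisfy (3.3) and are pairwise incongruent modulo $p^\ell$. Let $L$ be the least positive integer with $1.01^{-L}<e^{-t}p^{-m}$. Then $L\ll d^2+t$.

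Apply Proposition 2.1 to each $g^F$, with $B=\mathbb Z_p$. By Fubini's theorem, some point $a$ belongs to the resulting set $E$ for at least $(2p^m)^{-L}|\mathcal F|$ of the polynomials $F$. The covering intervals may be taken to start in $[0,j)$, so there are at most $(j+1)^L$ possibilities for their union.

We thus obtain a set $U$ of at most $mL$ integers and a subset $\mathcal F'\subset\mathcal F$ such that
$$|\mathcal F'|\ge\big(2p^m(j+1)\big)^{-L}|\mathcal F|,$$
and $g^F$ is flat on $B_u(a)$ for all $F\in\mathcal F'$ and all $u\in[0,j)\smallsetminus U$.

Let $N_u$ be the number of classes modulo $p^\ell$ among the polynomials $F_{a,u}$, $F\in\mathcal F'$. Then $N_0=|\mathcal F'|$. Also $N_j\le p^\ell$, since $F_{a,j}$ is constant modulo $p^j$.

The class of $F_{a,u}$ determines that of $F_{a,u+1}$. The fibres of this map have at most $p^{d(d+1)/2}$ elements, so $N_u\le p^{d(d+1)/2}N_{u+1}$ for every $u$. For $u\in[0,j)\smallsetminus U$, Lemma 3.2 gives $N_u=N_{u+1}$. Consequently
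$$|\mathcal F|\le p^{\ell}\Big(2(j+1)\,p^{m+md(d+1)/2}\Big)^L .$$

There are at most $p^m$ values of $\xi$. Each class modulo $p^\ell$ of polynomials of degree at most $d$ splits into $p^{4d^2(d+1)}$ classes modulo $p^j$. Multiplying the three bounds proves the theorem. ∎

## 4. Integer polynomials on small $p$-adic balls

**4.1.** Theorem 3.1 is useful only when $d$ is small, while our polynomials have degree comparable to $j$. On a ball of level $u$, however, only the terms of degree less than $j/u$ are visible modulo $p^j$. We show that, for suitable $u$ and on most balls, these terms already determine the polynomial.

Let $\mathcal P(n,h)$ be the set of integer polynomials of degree less than $n$ with coefficients in $[-h,h]$. Let $M(P)$ be the Mahler measure of $P$, and let $\|P\|_1$ be the sum of the absolute values of its coefficients. Recall that $M$ is multiplicative, and that $1\le M(P)\le\|P\|_1$ for nonzero $P\in\mathbb Z[X]$. We use three classical results.

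- (Dobrowolski [Do].) Let $n\ge2$. If $P\in\mathbb Z[X]$ is irreducible, has degree between $1$ and $n$, and $\pm P$ is neither $X$ nor cyclotomic, then $\log M(P)\gg(\log n)^{-3}$.
- (Mahler [Ma].) If $P$ has degree $r\ge1$, then $|\operatorname{disc}P|\le r^rM(P)^{2r-2}$.
- (Erdős–Turán [ET].) Let $P=\sum_{i=0}^rc_iX^i$ with $c_0c_r\ne0$. The number of complex roots with argument in an arc of length $\beta$ differs from $r\beta/2\pi$ by at most $16\big(r\log(\|P\|_1/\sqrt{|c_0c_r|})\big)^{1/2}$.

Letting the arc shrink to a point, we see that every nonzero root of a nonzero $P\in\mathcal P(n,h)$ has multiplicity $O_h(\sqrt{n\log n})$.

For $a\in\mathbb Z_p^\times$ put $w(a)=v\big(a^{2(p-1)}-1\big)$.

**Proposition.** *Let $n\ge2$, $1\le u\le n$ and $a\in\mathbb Z_p^\times$. Every nonzero $P\in\mathcal P(n,h)$ satisfies*
$$v(P_{a,u})\ll_h\sqrt{n\log n}\,\Big((\log n)^4\sqrt u+w(a)\Big).$$

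The proof controls clusters of roots by the discriminant, as is customary in metric number theory [Sp]. Dobrowolski's theorem is used to bound the number of factors, as in [BV].

*Proof.* Write $P=cX^iP_1P_2$. Here $c$ is an integer with $|c|\le h$, the polynomial $P_1$ is a product of cyclotomic polynomials, and $P_2$ is primitive and divisible neither by $X$ nor by a cyclotomic polynomial. The factor $cX^i$ contributes $O_h(1)$ to $v(P_{a,u})$.

*The cyclotomic part.* Let $\zeta$ be a root of $P_1$ with $v(a-\zeta)>0$. The reduction of $\zeta$ lies in $\mathbb F_p^\times$, so the prime-to-$p$ part of its order divides $p-1$. The $p$-part of its order is at most $2n$, because $\zeta$ has degree at most $n$.

Let $p^J$ be the largest power of $p$ not exceeding $2n$, and let $N=2(p-1)p^J$. Then all these $\zeta$ satisfy $\zeta^N=1$, and
$$\sum_{\zeta^N=1}v(a-\zeta)=v(a^N-1)=w(a)+J .$$
By (1.1) and the bound on multiplicities,
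$$v\big((P_1)_{a,u}\big)\ll_h\sqrt{n\log n}\,\big(w(a)+\log n\big). \tag{4.1}$$

*The remaining part.* We may assume $P_2$ is nonconstant. Let $R$ be the product of its distinct irreducible factors. Since $M(P_2)\le hn$, Dobrowolski's theorem shows that each factor has multiplicity $O_h((\log n)^4)$. Hence
$$v\big((P_2)_{a,u}\big)\ll_h(\log n)^4\,v(R_{a,u}). \tag{4.2}$$

Let $\alpha_1,\dots,\alpha_r$ be the roots of $R$, and put $v^-=\min(v,0)$. Since $R$ is primitive, its leading coefficient has valuation $-\sum_iv^-(\alpha_i)$. Therefore
$$v(\operatorname{disc}R)=\sum_{i\ne i'}\Big(v(\alpha_i-\alpha_{i'})-v^-(\alpha_i)-v^-(\alpha_{i'})\Big).$$
Every summand is nonnegative. If both roots are integral, the summand is at least $\min\big(v(a-\alpha_i),v(a-\alpha_{i'})\big)$.

For $s\geq0$ let $\kappa(s)$ be the number of roots of $R$ with $v(a-\alpha_i)>s$. Such roots are integral. By Mahler's inequality,
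$$\int_0^u\kappa(s)\big(\kappa(s)-1\big)\,ds\le v(\operatorname{disc}R)\ll_h n\log n .$$
Now (1.1) and the Cauchy–Schwarz inequality give
$$v(R_{a,u})=\int_0^u\kappa(s)\,ds\le u+\int_0^u\max\big(\kappa(s)-1,0\big)\,ds\ll_h\sqrt{un\log n}.$$
Together with (4.1) and (4.2), this proves the proposition. ∎

**4.2. Corollary.** *Fix positive integers $A,h$. Let $j$ be sufficiently large, and put*
$$u=\big\lceil j/(\log j)^{10}\big\rceil,\qquad d=\big\lfloor(\log j)^{10}\big\rfloor.$$
*Let $a\in\mathbb Z_p^\times$ satisfy $w(a)\le j^{1/3}$. Then the polynomials $F_{a,u}\bmod p^j$, where $F\in\mathcal P(Aj,h)$, are distinct and have degree at most $d$.*

*Proof.* A difference $P$ of two distinct such polynomials lies in $\mathcal P(Aj,2h)$. By Proposition 4.1, $v(P_{a,u})\ll j(\log j)^{-1/2}$, so $v(P_{a,u})<j$ for large $j$. The coefficient of $X^i$ in $F_{a,u}$ is divisible by $p^{iu}$, and $iu>j$ for $i>d$. ∎

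## 5. Equidistribution of a single digit

**5.1.** Let $\nu$ be a finite measure on $\mathcal O$, and let $r\in\mathcal N_S$. Denote by $\nu^{[r]}$ the measure which gives each class modulo $r$ the same mass as $\nu$, and is proportional to $\lambda$ on each class. Let $\|\cdot\|$ be the $L^1$ norm. For a prime $p\mid r$ put
$$\Delta_{r,p}(\nu)=\big\|\nu^{[r]}-\nu^{[r/p]}\big\|=\sum_{x\bmod r}\Big|\nu(x+r\mathcal O)-\tfrac1p\,\nu\big(x+\tfrac rp\mathcal O\big)\Big| .$$
This functional is convex, translation invariant, and at most $2\nu(\mathcal O)$. In particular, it does not increase under convolution with a probability measure.

If $\omega$ is a measure on integer polynomials and $a\in\mathcal O$, let $\omega_a$ be its image under $F\mapsto F(a)$.

**Theorem.** *Fix positive integers $A,h$. Let $j$ be sufficiently large in terms of $S,A,h$, and let $1\le t\le j^{1/4}$. Let $r\in\mathcal N_S$, and let $p\in S$ divide $r$ exactly $j$ times. Suppose $\omega$ is a measure on $\mathcal P(Aj,h)$ of total mass at most $1$ such that*
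$$\omega(\{F\})\le r^{-1}\exp\big(-t(\log j)^{61}\big)\quad\text{for all }F. \tag{5.1}$$
*Then*
$$\int_{\mathcal O^\times}\Delta_{r,p}(\omega_a)\,d\lambda(a)\ll_S e^{-t}.$$

*Proof.* Write $r=r'p^j$ and $a=(a',z)$, where $z\in\mathbb Z_p^\times$ and $a'$ collects the other components. We fix $a'$ and bound the integral over $z$.

Identify $\mathbb Z/r\mathbb Z$ with $\mathbb Z/r'\mathbb Z\times\mathbb Z/p^j\mathbb Z$. Let $s_y(z,x)\in\{0,\pm1\}$ be the sign of the term indexed by $(y,x)$ in the sum defining $\Delta_{r,p}(\omega_a)$. Put
$$f_y(z,x)=\frac12\Big(s_y(z,x)-\frac1p\sum_{i=0}^{p-1}s_y(z,x+ip^{j-1})\Big).$$
Averaging over the last digit of $x$ is a self-adjoint operation. Therefore
$$\Delta_{r,p}(\omega_a)=2\sum_F\omega(\{F\})\,f_{y(F)}\big(z,F(z)\big),\qquad y(F)=F(a')\bmod r'. \tag{5.2}$$

Let $u,d$ be as in Corollary 4.2, and partition $\mathbb Z_p^\times$ into balls of level $u$. By Lemma 1.2, the balls on which $w>j^{1/3}$ everywhere have total measure at most
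$$2p\cdot p^{-j^{1/3}/(2p)}\ll e^{-t}.$$
On these balls we use the bound $\Delta_{r,p}\le2$.

Every other ball has the form $B=B_u(z_0)$ with $w(z_0)\le j^{1/3}$. Call $F\in\mathcal P(Aj,h)$ *rich* if the average of $f_{y(F)}(z,F(z))$ over $z\in B$ has modulus at least $e^{-t}$.

For each $y$, the function $(z_1,x)\mapsto f_y(z_0+p^uz_1,x)$ is $j$-oscillating. Apply Theorem 3.1 to it and to the polynomials $F_{z_0,u}$, truncated at degree $d$. By Corollary 4.2, the number of rich $F$ with $y(F)=y$ is at most
$$p^j\exp\big(C(d^4+\log j)(d^2+t)\big)\le p^j\exp\big(4Ct(\log j)^{60}\big).$$
There are $r'$ values of $y$. So by (5.1) the rich polynomials have total mass at most $e^{-t}$, once $j$ is large. By (5.2), the average of $\Delta_{r,p}(\omega_a)$ over $z\in B$ is then at most $4e^{-t}$. ∎

## 6. Proof of Theorems 0.2 and 0.3

**6.1.** Let $\mu^n$ be the law of $\sum_{i<n}b_iX^i$. It is supported on $\mathcal P(n,h)$ for some $h=h(\mu)$, and
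$$2\,\delta_{q,a}(n)=\big\|(\mu^n_a)^{[q]}-\lambda\big\| .$$
Put $Q=\prod_{p\in S}p$. By (0.2) we have $\max\mu<1$, so we can fix a positive integer $A$ with
$$(\max\mu)^A\le(eQ)^{-1}. \tag{6.1}$$

For $q\in\mathcal N_S$, let $k=k(q)$ be the largest exponent of a prime in $q$. Thus $k\asymp\log q$. Put $q_j=\gcd(q,Q^j)$.

We pass from $q_{j-1}$ to $q_j$ by multiplying by the necessary primes one at a time, in increasing order. Let $\mathcal C_j(q)$ be the set of pairs $(r,p)$ such that one of these steps leads from $r/p$ to $r$. There are at most $|S|$ such pairs. In each of them $r$ divides both $q$ and $Q^j$, and $p$ divides $r$ exactly $j$ times.

For $J\le k$ and every finite measure $\nu$, the triangle inequality gives
$$\big\|\nu^{[q]}-\nu^{[q_J]}\big\|\le\sum_{J<j\le k}\ \sum_{(r,p)\in\mathcal C_j(q)}\Delta_{r,p}(\nu). \tag{6.2}$$
A similar decomposition is used for composite moduli in [EV].

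By (6.1), the atoms of $\mu^{Aj}$ are at most $Q^{-j}e^{-j}$. Hence, for large $j$,
$$\text{every }\omega\le\mu^{Aj}\text{ satisfies (5.1) for all }(r,p)\in\mathcal C_j(q)\text{ and }1\le t\le j^{1/4}. \tag{6.3}$$

**6.2.** We first show that the mixing time has the right order of magnitude.

**Lemma.** *For almost every $a\in\mathcal O^\times$, we have $\delta_{Q^J,a}(AJ)\to0$ as $J\to\infty$.*

*Proof.* For $j\le J$ the set $\mathcal C_j(Q^J)$ does not depend on $J$. Call it $\mathcal C_j$, and put
$$c_j(a)=\sum_{(r,p)\in\mathcal C_j}\Delta_{r,p}(\mu_a^{Aj}).$$
By (6.3) and Theorem 5.1 with $t=j^{1/4}$, the series $\sum_jc_j$ is integrable on $\mathcal O^\times$. So it converges for almost every $a$.

For $j\le J$, the measure $\mu_a^{AJ}$ is the convolution of $\mu_a^{Aj}$ with a probability measure. Thus for $J_0\le J$, inequality (6.2) gives
$$2\,\delta_{Q^J,a}(AJ)\le2\,\delta_{Q^{J_0},a}(AJ)+\sum_{j>J_0}c_j(a).$$

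For fixed $J_0$, the first term on the right tends to $0$ as $J\to\infty$. Indeed, by (0.2) the nontrivial Fourier coefficients of $\mu$ modulo $Q^{J_0}$ have modulus less than $1$. Since $a$ is a unit, each nontrivial Fourier coefficient of $\mu_a^n$ modulo $Q^{J_0}$ is a product of $n$ of them. It remains to let $J_0\to\infty$. ∎

**6.3.** *Proof of Theorem 0.3.* At most $qe^{-T}$ words $(b_0,\dots,b_{n-1})$ in the support satisfy $I_n\le\log q-T$. The residues they produce have uniform measure at most $e^{-T}$. This gives the lower bound, for every $a$.

For the upper bound let $q$ be large, and put
$$k=k(q),\qquad t=(\log k)^2,\qquad J=\big\lceil(\log k)^8\big\rceil .$$
For $J<j\le k$ we then have $t\le j^{1/4}$ and $t(\log j)^{61}\le T$. Let $\omega^{q,n}$ be the restriction of $\mu^n$ to the polynomials with $I_n\ge\log q+T$. Its atoms are at most $q^{-1}e^{-T}$.

We claim that for all $n$, all $J<j\le k$ and all $(r,p)\in\mathcal C_j(q)$,
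$$\int_{\mathcal O^\times}\Delta_{r,p}(\omega_a^{q,n})\,d\lambda(a)\ll e^{-t}. \tag{6.4}$$

If $n\le Aj$, then $\omega^{q,n}$ is supported on $\mathcal P(Aj,h)$ and satisfies (5.1), because $r\le q$. So Theorem 5.1 applies directly.

If $n>Aj$, condition on $b_{Aj},\dots,b_{n-1}$. This expresses $\omega^{q,n}$ as a convex combination of measures, each of which is the translate of some $\omega\le\mu^{Aj}$ by a fixed polynomial. After evaluation at $a$, this translation does not affect $\Delta_{r,p}$. So (6.4) follows from (6.3), Theorem 5.1 and convexity.

Now put
$$Z_q(a)=\sum_{AJ\le n\le Ak}\ \sum_{J<j\le k}\ \sum_{(r,p)\in\mathcal C_j(q)}\Delta_{r,p}(\omega_a^{q,n}).$$
By (6.4), the integral of $Z_q$ over $\mathcal O^\times$ is $O\big(k^2e^{-(\log k)^2}\big)$. At most $(k+1)^{|S|}$ integers $q\in\mathcal N_S$ have $k(q)=k$. Hence the sum of the functions $Z_q$ over all large $q$ is integrable, and $Z_q(a)\to0$ for almost every $a$. Fix such an $a$ for which Lemma 6.2 also holds.

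Let $AJ\le n\le Ak$. Write $\mu^n_a=\omega^{q,n}_a+\rho$, where $\rho$ is a positive measure of mass $\mathbb P(I_n<\log q+T)$. Using (6.2), we obtain
$$
\begin{aligned}
2\,\delta_{q,a}(n)&\le\big\|(\omega_a^{q,n})^{[q]}-(\omega_a^{q,n})^{[q_J]}\big\|+\big\|\rho^{[q]}-\rho^{[q_J]}\big\|+2\,\delta_{q_J,a}(n)\\
&\le Z_q(a)+2\,\mathbb P(I_n<\log q+T)+2\,\delta_{Q^J,a}(AJ).
\end{aligned}
$$
In the last step we used that $q_J\mid Q^J$ and $n\ge AJ$. The first and third terms tend to $0$ as $q\to\infty$, and they do not depend on $n$. This proves the upper bound in the range $AJ\le n\le Ak$.

If $n<AJ$, then $I_n\ll J$. So $\mathbb P(I_n<\log q+T)=1$ for large $q$, and the bound is trivial.

Finally, (6.1) gives $I_{Ak}\ge k\log Q+k\ge\log q+T$ almost surely. Hence $\delta_{q,a}(Ak)\to0$, and the range $n>Ak$ follows by monotonicity. ∎

**6.4.** *Proof of Theorem 0.2.* If $\mu$ is uniform on its support, then $\sigma=0$ and $I_n=nH$. By Theorem 0.3, $\delta_{q,a}(n)$ tends to $1$ for $nH\le\log q-T$, and to $0$ for $nH\ge\log q+T$. This gives both assertions.

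Otherwise $\sigma>0$. Fix $s\in\mathbb R$, and let $n=\big\lfloor H^{-1}\log q+s\sqrt{\log q}\big\rfloor$. Since $T=o(\sqrt n)$, the central limit theorem shows that both probabilities in Theorem 0.3 tend to $\Phi(-sH^{3/2}/\sigma)$. Therefore
$$\delta_{q,a}(n)\to\Phi\big(-sH^{3/2}/\sigma\big).$$
The limit is continuous and strictly decreasing in $s$. It equals $\varepsilon$ at $s=\sigma H^{-3/2}\Phi^{-1}(1-\varepsilon)$. As $\delta_{q,a}$ is non-increasing, the formula for $\tau_{q,a}(\varepsilon)$ follows. ∎

## 7. More on the $ax+b$ chain

**7.1. Dependent increments.** Theorem 5.1 assumes no independence, so it applies to polynomial hashing of an arbitrary source. Fix $p,A,h$ and $\eta\in(0,1)$. Let $\omega$ be a probability measure on $\mathcal P(Ak,h)$ with atoms at most $p^{-k}\exp(-(\log k)^{63})$, and put $J=\lceil\eta k\rceil$.

Apply Theorem 5.1 with $S=\{p\}$, with $\lceil A/\eta\rceil$ in place of $A$, and with $t=(\log k)^2$. Summing over $J<j\le k$ gives, for large $k$,
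$$\int_{\mathbb Z_p^\times}\big\|\omega_a^{[p^k]}-\omega_a^{[p^J]}\big\|\,d\lambda(a)\ll k\,e^{-(\log k)^2}.$$
Thus for most $a$, the top $k-J$ digits of $F(a)\bmod p^k$ are close to being uniform and independent of the remaining digits.

**7.2. Other moduli.** The proof uses the finiteness of $S$. The loss in Theorem 3.1 is a power of $p$, which is harmless only when $p$ divides $q$ to a high power. In particular, our argument gives nothing for squarefree moduli.

**7.3. The window and the exceptional set.** We have not tried to optimize the exponent $64$, and we do not know whether the window is bounded when $\mu$ is uniform on its support. Nor have we determined the Hausdorff dimension of the set of multipliers for which Theorem 0.2 fails.
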